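\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Nc}{\mathcal N}
\newcommand{\se}{\mathfrak s_\e}
\newcommand{\rh}{\mathfrak r_h}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The Peierls stress for nonlocal equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Peierls stress, that is, the largest stress under which a dislocation can stay at rest, for the Peierls--Nabarro equation on a lattice and in a periodically modulated medium. When the period is $2\pi\e$ and the dislocation has unit width, this threshold equals $(\Theta+o(1))\,\e^{-1-\kappa}e^{-1/\e}$. The exponent $\kappa$ is explicit, and the constant $\Theta$ is positive for every lattice model considered and for generic modulations. The classical formula has $\kappa=0$, so in general it is wrong by a power of $\e$.

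We also find the mean velocity of the dislocation beyond the threshold. The proofs combine a band-limited auxiliary problem, a nonlinear Volterra equation in the frequency variable, and a sliding method.
\end{abstract}

\maketitle

\section{Introduction}

A dislocation in a crystal stays at rest until the applied stress reaches a threshold, and then it glides. Estimating this threshold, now called the \emph{Peierls stress}, is the task for which Peierls \cite{P} and Nabarro \cite{N} developed their model. In suitable units the model describes the dislocation by the heteroclinic solution
\begin{equation}\label{Q}
Q(x):=\pi+2\arctan x\qquad\text{of}\qquad \sqrt{-\Delta}\,Q+\sin Q=0,
\end{equation}
where $\sqrt{-\Delta}$ has symbol $|\xi|$. See \cite{T} for the classification of the bounded solutions of this equation and \cite{FIM} for its relation with atomistic models.

Equation \eqref{Q} is invariant under translations, so by itself it offers no resistance to motion. The classical remedy is to freeze the profile $Q$ and to sum its misfit energy over a lattice. For a lattice of spacing $2\pi\e$ this predicts the threshold
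\begin{equation}\label{classical}
2\,\e^{-1}e^{-1/\e}.
\end{equation}
This is the form given in \cite{JD}. The original computations used a different summation and had twice this exponent, see \cite{H,N50}. The recipe has no error control: the true profile differs from $Q$ by powers of $\e$, while the effect to be measured is exponentially small. In this paper we compute the threshold of the full equation.

\medskip
We consider
\begin{equation}\label{EQ}
\Lc_\e u(x)+a(x/\e)\sin u(x)=\sigma\qquad\text{for }x\in\e X,
\end{equation}
where $\sigma\in\R$ is the applied stress and $\Lc_\e$ has symbol $\phi(\e\xi)/\e$. Two settings are treated together.

\begin{itemize}
\item[(C)] \emph{Modulated medium.} Here $X=\R$ and $\phi(\xi)=|\xi|$, so $\Lc_\e=\sqrt{-\Delta}$. The function $a(\theta)=\sum_n a_ne^{in\theta}$ is positive, with $\sum_n|a_n|<\infty$ and $a_0=1$. We set $\gamma:=0$.
\item[(L)] \emph{Lattice.} Here $X=2\pi\Z$, $a\equiv1$ and
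\[
\Lc_\e u(x)=\frac1{2\e}\sum_{j\ge1}K_j\big(2u(x)-u(x+2\pi\e j)-u(x-2\pi\e j)\big),
\]
where the $K_j\ge0$ are summable and $K_1>0$. Thus $\phi(\xi)=\sum_jK_j(1-\cos2\pi j\xi)$. We assume that $\phi(\xi)=|\xi|-\gamma\xi^2+O(|\xi|^3)$ as $\xi\to0$, for some $\gamma\in\R$.
\end{itemize}
At $\sigma=0$, setting (C) is the perturbed Peierls--Nabarro model of Dipierro, Patrizi and Valdinoci \cite{DPV}. We define
\begin{equation}\label{kappa}
\kappa_a:=\sum_{n\ne0}\frac{|a_n|^2}{|n|},\qquad \kappa:=\gamma+\kappa_a,\qquad \se:=\e^{-1-\kappa}e^{-1/\e},
\end{equation}
with $\kappa_a=0$ in setting (L).

\begin{definition}\label{DEF}
A \emph{transition} is a continuous function $u:\e X\to[-1,2\pi+1]$ such that
\[
\limsup_{x\to-\infty}u(x)<1\qquad\text{and}\qquad\liminf_{x\to+\infty}u(x)>2\pi-1.
\]
A \emph{dislocation under the stress $\sigma$} is a transition that solves \eqref{EQ} (in the sense of distributions, in setting (C)).
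\end{definition}

No monotonicity and no closeness to $Q$ are required. Our main result is the following.

\begin{theorem}\label{MAIN}
There is $\Theta\ge0$ with the following property. For all small $\e>0$, the set of stresses under which a dislocation exists is a nonempty compact interval $[\sigma_-(\e),\sigma_+(\e)]$, and
\[
\sigma_\pm(\e)=\pm\big(\Theta+o(1)\big)\,\e^{-1-\kappa}\,e^{-1/\e}\qquad\text{as }\e\searrow0.
\]
Moreover:
\begin{itemize}
\item[(i)] In setting {\rm(L)}, $\Theta>0$ always.
\item[(ii)] In setting {\rm(C)}, $\Theta>0$ whenever $a_n\ge0$ for all $n$ and $a_1>0$.
\item[(iii)] In setting {\rm(C)}, $\Theta^2$ is a real analytic function of $a$ for the norm $|a|:=\sum_n|a_n|$, and $\Theta=2|a_1|+O(|a-1|^2)$. In particular, $\Theta>0$ for an open and dense set of modulations.
\end{itemize}
\end{theorem}

The same constant governs the motion beyond the threshold.

\begin{theorem}\label{MOTION}
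Let $\lambda\in\R$ and $\delta>0$. For all small $\e$ the following holds. Let $u$ be the bounded solution of
\begin{equation}\label{PAR}
\partial_tu+\Lc_\e u+a(x/\e)\sin u=\lambda\,\se
\end{equation}
whose initial datum is any transition. Let $x(t)$ be either $\inf\{x:u(t,x)\ge\pi\}$ or $\sup\{x:u(t,x)\le\pi\}$. Then
\[
\limsup_{t\to+\infty}\left|\frac{x(t)}{t\,\se}+\operatorname{sign}(\lambda)\sqrt{(\lambda^2-\Theta^2)_+}\right|\le\delta.
\]
\end{theorem}

In physical terms, Theorem \ref{MAIN} confirms the exponential factor in \eqref{classical} and shows that the power in front of it is not universal. The following examples all have \eqref{Q} as their limit equation.
\begin{itemize}
\item For the square root of the discrete Laplacian, $\phi(\xi)=|\sin\pi\xi|/\pi$ and $\kappa=0$.
\item For the Riemann sums of the integral defining $\sqrt{-\Delta}$, we have $K_j=(\pi j)^{-2}$ and $\phi(\xi)=|\xi|-\xi^2$ for $|\xi|\le1$. Hence $\kappa=1$.
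\item For a screw dislocation in the square lattice, with harmonic bonds except across the slip line,\footnote{Take unit springs on $\Z^2$, and give each bond crossing one horizontal line the energy $\pi\e(1-\cos u)$, where $u$ is the jump of the displacement. Eliminating the two half-lattices gives $2\pi\phi=(2-2\cos2\pi\xi)+(1-\varrho)$. Here $\varrho\in(0,1]$ solves $\varrho+\varrho^{-1}=4-2\cos2\pi\xi$. It is the characteristic function of the point at which simple random walk leaves a half-plane, so $K_j\ge0$. One finds $\phi(\xi)=|\xi|+\pi\xi^2+O(|\xi|^3)$.} $\kappa=-\pi$. The Peierls stress is of order $\e^{\pi-1}e^{-1/\e}$, smaller than \eqref{classical} by a factor $\e^\pi$.
\item For $a(\theta)=1+\delta\cos\theta$ with $0<\delta<1$, we have $\Theta>0$ and $\kappa=\delta^2/2$. The frozen profile predicts $\delta\e^{-1}e^{-1/\e}$, which is off by an unbounded factor however small $\delta$ is.
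\end{itemize}

\medskip
Heteroclinic solutions of nonlocal equations in modulated media were constructed by variational methods in \cite{DPV,CMY}, and chaotic orbits for operators of order greater than one in \cite{DPV0}. These results concern zero stress and do not measure how strongly the solutions are pinned. The motion of dislocations under stress when $a$ is constant is studied in \cite{GM}.

For ordinary differential equations and area-preserving maps, the analogue of Theorem \ref{MAIN} is the exponentially small splitting of separatrices. We refer to \cite{DS,Tr,BFGS} for rapidly forced systems, to Gelfreich's proof \cite{G} of Lazutkin's formula for the standard map, and to \cite{KC} for a formal treatment of pinning on lattices. The rigorous results continue stable and unstable manifolds to complex time. Equation \eqref{EQ} has no finite-dimensional phase space, and its solutions approach the equilibria only algebraically. For lattices with long-range interactions, the closest rigorous work known to us is that of Jenkinson and Weinstein \cite{JW}, who prove exponentially small \emph{upper} bounds for the Peierls--Nabarro barrier of discrete Schr\"odinger solitons. We know of no earlier rigorous asymptotic formula, or lower bound, for the Peierls stress of a wide dislocation in \eqref{EQ}.

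\medskip
The proof has three steps.
\begin{itemize}
\item We restrict the frequencies of the profile to the first Brillouin zone. This produces a problem that is exactly invariant under translations and has no resonance.
\item We solve this problem in a complex strip that comes within $O(\e)$ of the singularity of the profile. That singularity is displaced from the one of $Q$ by about $\kappa\,\e\log(1/\e)$, which is the origin of the factor $\e^{-\kappa}$. As $\e\searrow0$, the rescaled Fourier transform solves a Volterra equation that preserves positivity.
\item We remove the restriction on the frequencies. The correction is of order $e^{-1/(2\e)}$, up to a power of $\e$, but it enters the stress only quadratically and with a gain of a factor $\e$.
\end{itemize}
Several ideas come from earlier work. A reduction to the Brillouin zone is used in \cite{JW}. The Volterra equation is the counterpart of the Borel-transformed inner equation of \cite{HM}, and positivity was used to show that a splitting constant is nonzero in \cite{S}. Logarithmic corrections to the exponent occur for certain rapidly forced oscillators in \cite{BFGS}. The barriers used for Theorem \ref{MOTION} are of the type introduced in \cite{FM}. Apart from standard functional analysis and comparison principles, the proofs are self-contained. They use the explicit form of $Q$, and we make no claim for other potentials or other fractional orders.

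\medskip
Section \ref{S2} fixes the notation and Section \ref{S3} contains two linear estimates. The band-limited profile is built in Section \ref{S4}, and its limit is studied in Section \ref{S5}. The frequency cutoff is removed in Section \ref{S6}. Theorems \ref{MAIN} and \ref{MOTION} are proved in Sections \ref{S7} and \ref{S8}. Appendix \ref{APP} computes $\Theta$ for weak modulations.

\section{Notation}\label{S2}

\begin{itemize}
\item $\Ac$ is the Banach algebra of functions $f(\theta)=\sum_nf_ne^{in\theta}$ on $X/2\pi\Z$, with norm $|f|:=\sum_n|f_n|$. We write $\av f:=f_0$ and $f^\perp:=f-f_0$. In setting (L) the variable $\theta$ ranges over one point. Then $\Ac=\mathbb C$, only the index $n=0$ occurs, and $e^{il\theta}=1$ for all $l\in\Z$.

\item Given $N\ge1$ and $h>0$ with $Nh\le1/2$, we set
\begin{equation}\label{w}
w:=1+h\Big(\kappa\log(Nh)-\frac\kappa2+\kappa_a\Big)\qquad\text{and}\qquad\e:=hw.
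\end{equation}
For fixed $N$, every small $\e$ is of this form. Dilating $x$ by the factor $w$ turns \eqref{EQ} into
\begin{equation}\label{EQh}
\Lc_hu+w\,a(x/h)\sin u=w\sigma\qquad\text{on }hX.
\end{equation}
Since $1/h-1/\e=(w-1)/(hw)$, we have, as $h\searrow0$,
\begin{equation}\label{scales}
\rh:=h^{-1}e^{-1/h}=\big(N^{-\kappa}e^{\kappa/2-\kappa_a}+o(1)\big)\,\se.
\end{equation}

\item $\Wc$ is the Banach algebra of functions $f(y,\theta)=\int_\R\hat f(k)e^{iky}\,dk$, with $\hat f(k)\in\Ac$ and $\|f\|:=\int|\hat f(k)|\,dk<\infty$. The sum $\Ac\oplus\Wc$ is a Banach algebra with unit. We use the pairing
\[
(f,g):=\int_\R\av{\hat f(k)\hat g(-k)}\,dk,\qquad |(f,g)|\le\|f\|\sup|\hat g|.
\]
The operator $P$ restricts $\hat f$ to $|k|\le1/(2h)$, and $\Lambda$ multiplies $\hat f_n(k)$ by $\phi(hk+n)/h$. We also let $\Lambda$ act on $\Ac$, taking $k=0$, and on $Q(y)$, taking $\hat Q(k)=e^{-|k|}/(ik)$.

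\item For $E:\R\to\Ac$ we write $[E]:=\int_\R e^{-|k|}E(k)e^{iky}\,dk$. Then
\begin{equation}\label{Qhat}
Q'=1-\cos Q=[1]\qquad\text{and}\qquad1-e^{iQ}=[2\cdot\mathbf 1_{\{k>0\}}].
\end{equation}
Products are given by $[E][\tilde E]=[E\diamond\tilde E]$, where, for $k>0$,
\begin{equation}\label{diamond}
(E\diamond\tilde E)(k)=(E\star\tilde E)(k)+\int_0^\infty e^{-2j}\big(E(-j)\tilde E(k+j)+E(k+j)\tilde E(-j)\big)\,dj,
\end{equation}
and symmetrically for $k<0$. Here $(E\star\tilde E)(k):=\int_0^kE(j)\t{}ilde E(k-j)\,dj$. For $k>0$ we also set
\[
\Sc_\pm E(k):=\int_0^kE(j)\,dj+\int_0^\infty e^{-2j}\big(E(-j)\pm\overline{E(-k-j)}\big)\,dj-\frac{E(k)\pm\overline{E(-k)}}2.
\]

\item Let $\chi$ be the indicator function of $[0,1/2]$. For $\eta\ge0$ we put
\[
\mu(\eta):=\frac{\chi(\eta)\,\eta}{\phi(\eta)},\qquad B(\eta)f:=\chi(\eta)\sum_{n\ne0}\frac{(af)_n}{|\eta+n|}\,e^{in\theta},\qquad b:=B(0)1.
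\]
In setting (L), $B=0$. The function $b$ is real and $\av{ab}=\kappa_a$. For all $\eta\ge0$,
\begin{equation}\label{mu}
|\mu-1|\le C\eta,\quad|\mu-1-\gamma\eta|\le C\eta^2,\quad\|B(\eta)\|\le C,\quad\|B(\eta)-B(0)\|\le C\eta.
\end{equation}
\end{itemize}
Until $N$ is chosen in Section \ref{S4}, the constants $C$ depend only on $\phi$ and on an upper bound for $|a|$. Afterwards they may also depend on $N$. They never depend on $h$.

\section{Weighted estimates and a linear equation}\label{S3}

For $\rho>0$ let
\[
\alpha(\rho):=\rho^{-1/4}(1+\rho)^{-2}e^\rho\qquad\text{and}\qquad\beta(\rho):=\Big(\frac\rho{1+\rho}\Big)^{3/4}\alpha(\rho).
\]
Near zero these weights behave like $\rho^{-1/4}$ and $\rho^{1/2}$. At infinity both behave like $\rho^{-9/4}e^\rho$. Hence
\begin{gather}
\beta\le\alpha,\quad1+|\log\rho|\le C\alpha,\quad\rho^{1/2}+\rho\le C\beta,\quad\beta(\rho')\le C\beta(\rho)\ \text{ for }\rho'\le\rho,\label{W1}\\
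\alpha\star\alpha\le C\beta,\qquad\int_0^\rho\alpha\le C\min\{\rho^{1/4},1\}\,\beta(\rho),\qquad\int_0^\rho\frac{\beta(\rho')}{\rho'}\,d\rho'\le C\beta(\rho).\label{W2}
\end{gather}
From now on $\rho:=Nh(1+|k|)$, and we write $\alpha_k:=\alpha(\rho)$ and $\beta_k:=\beta(\rho)$. Since $Nh\le1/2$, for $k,j\ge0$ we have
\begin{equation}\label{W3}
\alpha_{k+j}\le e^{j/2}\alpha_k\qquad\text{and}\qquad\beta_{k+j}\le\Big(\frac{1+k+j}{1+k}\Big)^{1/2}e^{j/2}\beta_k.
\end{equation}

\begin{lemma}\label{L1}
If $|E(k)|,|\tilde E(k)|\le h\alpha_k$ on $\R$, then
\begin{equation}\label{E1}
|E\diamond\tilde E|\le CN^{-1}h\beta_k\qquad\text{and}\qquad|\Sc_\pm E|\le CN^{-1}\min\{\rho^{1/4},1\}\,\beta_k.
\end{equation}
If $|E(k)|\le h\beta_k$ on $\R$, then
\begin{equation}\label{E2}
|\Sc_\pm E|\le Ch(1+k)\beta_k.
\end{equation}
\end{lemma}

\begin{proof}
We may take $k>0$. As $Nh\le\min\{\rho,1/2\}$,
\begin{equation}\label{alpha0}
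h\alpha_0\le CN^{-1}\min\{\rho,1\}^{3/4}\qquad\text{and}\qquad h\alpha_k\le N^{-1}\min\{\rho,1\}\,\alpha_k.
\end{equation}
By \eqref{W2}, the first term in \eqref{diamond} is at most $h^2(Nh)^{-1}(\alpha\star\alpha)(\rho+Nh)\le CN^{-1}h\beta_k$. By \eqref{W3} and \eqref{alpha0}, the second is at most $Ch^2\alpha_0\alpha_k\le CN^{-1}h\beta_k$.

Next, $|\Sc_\pm E|\le N^{-1}\int_0^\rho\alpha+Ch(\alpha_0+\alpha_k)$, and \eqref{W2} and \eqref{alpha0} give the second bound in \eqref{E1}. Estimate \eqref{E2} follows from \eqref{W3} and the last property in \eqref{W1}.
\end{proof}

In these variables, the linearization of \eqref{Q} will be the operator $\ell:=\ell_0-D$, acting on scalar functions of $k>0$, where
\[
\ell_0y:=(1+k)y-\int_0^ky\qquad\text{and}\qquad Dy:=\int_0^\infty e^{-2j}\big(y(k+j)-y(j)\big)\,dj.
\]
One checks directly that
\[
\ell_0^{-1}f=\frac{f(k)}{1+k}+\int_0^k\frac{f(j)}{(1+j)^2}\,dj,
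\]
and that, for locally Lipschitz $y$ of moderate growth,
\begin{equation}\label{ellprime}
(\ell y)(0)=y(0)\qquad\text{and}\qquad(\ell y)'=(1+k)y'-\int_0^\infty e^{-2j}y'(k+j)\,dj.
\end{equation}
We have $\int_0^\infty e^{-2j}\big((1+k+j)^{-1}+\frac12(1+k+j)^{-2}\big)\,dj=\frac1{2(1+k)}$. So \eqref{ellprime} gives
\begin{equation}\label{explicit}
\ell1=1\qquad\text{and}\qquad\ell\Big(\log(1+k)+\frac12-\frac1{2(1+k)}\Big)=k.
\end{equation}

\begin{lemma}\label{L2}
The operator $\ell$ has a linear right inverse $\ell^{-1}$ such that, if $|f|\le h(1+k)\beta_k$, then
\[
|\ell^{-1}f|\le Ch\beta_k\qquad\text{and}\qquad|\ell^{-1}f-\ell_0^{-1}f|\le Ch\Big(\frac{\beta_k}{1+k}+\int_0^k\frac{\beta_j}{(1+j)^2}\,dj\Big).
\]
\end{lemma}

\begin{proof}
Let $y^0:=\ell_0^{-1}f$. By \eqref{W2}, $|y^0|\le Ch\beta_k$. The function $Dy^0$ vanishes at zero, and its derivative $2\int_0^\infty e^{-2j}y^0(k+j)\,dj-y^0(k)$ is bounded by $Ch\beta_k$. Consider the equation
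\[
(1+k)d(k)-\int_0^\infty e^{-2j}d(k+j)\,dj=(Dy^0)'(k).
\]
By \eqref{W3}, $\int_0^\infty e^{-2j}\beta_{k+j}(1+k+j)^{-1}\,dj\le\frac23\beta_k$. A Neumann series therefore gives a solution with $(1+k)|d|\le Ch\beta_k$.

Let $y^1:=\int_0^kd$. Then $|y^1|\le Ch\beta_k$ by \eqref{W2}, and $\ell y^1=Dy^0$ by \eqref{ellprime}. So $y:=y^0+y^1$ solves $\ell y=f$. Finally, $y-y^0=\ell_0^{-1}Dy$ and $|Dy|\le Ch\beta_k$, which gives the second estimate.
\end{proof}

\section{A band-limited heteroclinic profile}\label{S4}

We look for a real function $U(y,\theta)$, where $y$ is the position relative to the core of the dislocation and $\theta$ is the phase in the medium. With $\psi:=\partial_yU$, we require
\begin{equation}\label{BL}
\Lambda U+wP(a\sin U)=0\qquad\text{and}\qquad P\psi=\psi.
\end{equation}

Given $z:(0,\infty)\to\Ac$, extend it by $z(-k):=-\overline{z(k)}$ and set
\[
U:=Q-i[z]\qquad\text{and}\qquad E:=\sum_{j\ge1}\frac{z^{\diamond j}}{j!}.
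\]
Then $U$ is real, $\psi=[1+kz]$, and $1-e^{iU}=(1-e^{iQ})(1+[E])-[E]$. We insert \eqref{Qhat} and separate real and imaginary parts. This gives
\begin{equation}\label{ST}
\sin U=[iS],\quad1-\cos U=[T],\qquad\text{where }S=1+\Sc_-E\text{ and }T=1+\Sc_+E\text{ for }k>0.
\end{equation}

\begin{proposition}\label{PROFILE}
There is $N\ge1$ such that, for all small $h$, problem \eqref{BL} has a solution $U=Q-i[z]$ with $|z|+|E|\le Ch\alpha_k$. In particular,
\begin{gather}
\|U-Q\|+\|\psi-Q'\|+\sup_k\big|\hat\psi(k)-e^{-|k|}\big|\le Ch^{3/4},\label{close}\\
\big|\widehat{\sin U}(k)\big|+\big|\widehat{1-\cos U}(k)\big|\le Ce^{-(1-Nh)|k|}.\label{decay}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: the equations for $z$.} Define
\[
m:=-2\operatorname{Im}\int_0^\infty e^{-2j}z_0(j)\,dj\qquad\text{and}\qquad\Sigma:=\av{aS}+im.
\]
We shall solve, for $k>0$,
\begin{equation}\label{system}
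z^\perp=hw\,B(hk)S\qquad\text{and}\qquad1+kz_0=w\mu(hk)\,\Sigma.
\end{equation}
The Fourier transform of $\Lambda U$ has coefficients $\phi(hk+n)\hat\psi_n(k)/(ihk)$. Hence \eqref{system} says that
\begin{equation}\label{multiplier}
P\psi=\psi\qquad\text{and}\qquad\Lambda U+wP(a\sin U)=wm\,PQ'.
\end{equation}
The number $m$ is a Lagrange multiplier for the translations, and it will turn out to be zero.

For any $z$ extended as above,
\[
\Sc_-z=\int_0^kz-z(k)+\int_0^\infty e^{-2j}\big(z(k+j)-\overline{z(j)}\big)\,dj.
\]
Thus $\Sc_-z_0+im=kz_0-\ell z_0$. Since $\av a=1$, the second equation in \eqref{system} is equivalent to
\begin{equation}\label{mean}
\ell z_0=(w\mu-1)\Sigma+\av{a\Sc_-z^\perp}+\av{a\Sc_-(E-z)},
\end{equation}
where $\mu=\mu(hk)$. We write $z=z^\circ+\zeta$, with
\[
z^\circ:=h\kappa\Big(\log\rho-\frac1{2(1+k)}\Big)+hb.
\]
By \eqref{explicit} and \eqref{w},
\[
\ell z^\circ_0=(w-1)+\gamma hk+h\kappa_a(k-1),\qquad\text{while}\qquad\av{a\Sc_-(hb)}=h\kappa_a(k-1).
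\]
So \eqref{system} holds if $\zeta$ is a fixed point of the map $\mathcal T_h$ given by
\begin{equation}\label{Tmap}
(\mathcal T_h\zeta)^\perp:=h\big(wB(hk)S-b\big)\qquad\text{and}\qquad(\mathcal T_h\zeta)_0:=\ell^{-1}f,
\end{equation}
where
\begin{equation}\label{f}
f:=(w\mu-w-\gamma hk)+(w\mu-1)(\Sigma-1)+\av{a\Sc_-\zeta^\perp}+\av{a\Sc_-(E-z)}.
\end{equation}

\emph{Step 2: contraction.} We work in the unit ball of the norm
\[
\|\zeta\|_*:=\sup_{k>0}\frac{|\zeta_0(k)|}{h\beta_k}+N^{1/2}\sup_{k>0}\frac{|\zeta^\perp(k)|}{h\beta_k}.
\]
In this ball $|z|\le Ch\alpha_k$, by \eqref{W1}. For large $N$, Lemma \ref{L1} and \eqref{alpha0} give
\begin{equation}\label{nonlinear}
|E-z|\le CN^{-1}h\beta_k\qquad\text{and}\qquad|S-1|+|\Sigma-1|\le CN^{-1}\min\{\rho^{1/4},1\}\,\beta_k.
\end{equation}
The differences of $E-z$, $S$ and $\Sigma$ at two points $\zeta,\tilde\zeta$ of the ball obey the same bounds, multiplied by $\|\zeta-\tilde\zeta\|_*$.

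By \eqref{w}, $|w-1|\le CN^{-1}(Nh)^{3/4}$. Together with \eqref{W1}, this yields
\[
|w-1|+hk\le CN^{-1}\beta_k\qquad\text{and}\qquad(|w-1|+hk)\min\{\rho^{1/4},1\}\le Ch(1+k).
\]
From the first inequality, \eqref{mu} and \eqref{nonlinear} we get $|(\mathcal T_h\zeta)^\perp|\le CN^{-1}h\beta_k$.

We now bound the four terms of \eqref{f}. By \eqref{mu}, the first is at most $Chk(hk+|w-1|)$, and the second is at most $C(|w-1|+hk)|\Sigma-1|$. Hence both are at most $CN^{-1}h(1+k)\beta_k$. By \eqref{E2}, the third is at most $CN^{-1/2}h(1+k)\beta_k$ and the fourth is at most $CN^{-1}h(1+k)\beta_k$. Differences are estimated in the same way. Lemma \ref{L2} then gives
\[
\|\mathcal T_h\zeta\|_*\le CN^{-1/2}\qquad\text{and}\qquad\|\mathcal T_h\zeta-\mathcal T_h\tilde\zeta\|_*\le CN^{-1/2}\|\zeta-\tilde\zeta\|_*.
\]
We fix $N$ so that $CN^{-1/2}\le1/2$ and obtain a fixed point. Estimates \eqref{close} and \eqref{decay} follow from $h\alpha_k\le Ch^{3/4}e^{Nh|k|}$ and $\beta_k\le Ce^{Nh|k|}$, using \eqref{ST} and \eqref{E1}.

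\emph{Step 3: $m=0$.} We pair \eqref{multiplier} with $\psi$. First,
\[
(\Lambda U,\psi)=\sum_n\int\frac{\phi(hk+n)}{ihk}\,|\hat\psi_n(k)|^2\,dk=0,
\]
because the integrand is odd under $(k,n)\mapsto(-k,-n)$. Next, by Plancherel's theorem,
\[
(a\sin U,\psi)=\frac1{2\pi}\int\av{a\,\partial_y(1-\cos U)}\,dy=0.
\]
Finally, $(Q',\psi)=1+o(1)$ by \eqref{close}. Hence $m=0$ for small $h$.
\end{proof}

\section{Sending $h\searrow0$: a Volterra equation}\label{S5}

We now look at the profile at frequencies $k=\eta/h$.

\begin{proposition}\label{LIMIT}
For every $\eta>0$, the limit $q(\eta):=\lim_{h\searrow0}z(\eta/h)/h$ exists in $\Ac$, and $|q(\eta)|\le C\alpha(N\eta)$. Set
\begin{equation}\label{g}
\mathcal E:=\sum_{j\ge1}\frac{q^{\star j}}{j!}\qquad\text{and}\qquad g(\eta):=1+\int_0^\eta\mathcal E.
\end{equation}
Then $\int_0^{\eta/h}E\to g(\eta)-1$, and
\begin{equation}\label{inner}
q^\perp=B(\eta)g\qquad\text{and}\qquad1+\eta q_0=\mu(\eta)\av{ag}.
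\end{equation}
In setting {\rm(C)}, on any bounded set of modulations one can use a single $N$, and $g(1)$ is then an analytic function of $a$.
\end{proposition}

\begin{proof}
Call a family $\zeta=\zeta_h$ in the unit ball of $\|\cdot\|_*$ \emph{convergent} if $\zeta_h(\eta/h)/h$ has a limit $\omega(\eta)$ for every $\eta>0$. For such a family,
\[
z(\eta/h)/h\to q(\eta):=\kappa\log(N\eta)+b+\omega(\eta).
\]
Define $\mathcal E$ and $g$ from this $q$ by \eqref{g}.

At $k=\eta/h$, the last integral in \eqref{diamond} is $O(h^2\alpha_0)=o(h)$, and the terms of $\Sc_\pm E$ other than $\int_0^kE$ are $O(h^{3/4})$. Since $\alpha(N\eta+Nh)\le C\alpha(N\eta)$, dominated convergence gives
\[
E(\eta/h)/h\to\mathcal E(\eta),\qquad S(\eta/h)\to g(\eta),\qquad\Sigma(\eta/h)\to\av{ag(\eta)}.
\]
Consequently $f(\eta/h)$ converges to
\[
F(\eta):=\mu-1-\gamma\eta+(\mu-1)(\av{ag}-1)+\int_0^\eta\av{a(\omega^\perp+\mathcal E-q)}.
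\]
For bounded $\eta$ we have $|f(\eta/h)|\le C(h+\eta)^{3/2}$, so we can pass to the limit in the formula for $\ell_0^{-1}f$. By Lemma \ref{L2}, the difference $\ell^{-1}f-\ell_0^{-1}f$ is $o(h)$ at $k=\eta/h$. Thus $\mathcal T_h\zeta_h$ is again convergent, with limit $\mathcal T_0\omega$ given by
\begin{equation}\label{T0}
(\mathcal T_0\omega)^\perp=B(\eta)g-b\qquad\text{and}\qquad(\mathcal T_0\omega)_0=\frac{F(\eta)}\eta+\int_0^\eta\frac{F(\eta')}{\eta'^2}\,d\eta'.
\end{equation}

By induction, each iterate $\mathcal T_h^j(0)$ is convergent. These iterates approach the fixed point at the rate $2^{-j}$, uniformly in $h$. Hence the fixed point is convergent, with limit $\lim_j\mathcal T_0^j(0)$. Passing to the limit in \eqref{system} gives \eqref{inner}.

The map $\mathcal T_0$ involves no complex conjugation. With $\kappa=\av{ab}$, it depends holomorphically on $\omega$ and on $a\in\Ac$ with $\av a=1$. The estimates of Step 2 of Proposition \ref{PROFILE} apply to it, with $\rho=N\eta$, uniformly for $|a|$ bounded. Its fixed point is therefore holomorphic in $a$.
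\end{proof}

We define
\begin{equation}\label{Theta}
\Gamma:=2\av{e^{i\theta}a\,g(1)}\qquad\text{and}\qquad\Theta:=N^{-\kappa}e^{\kappa/2-\kappa_a}\,|\Gamma|.
\end{equation}

\begin{lemma}\label{POS}
We have $\Gamma>0$ in setting {\rm(L)}. The same holds in setting {\rm(C)} if $a_n\ge0$ for all $n$ and $a_1>0$.
\end{lemma}

\begin{proof}
By \eqref{T0}, all the Fourier coefficients of $q$ and $g$ are real. Let $\mathsf P:=1+\eta q$. Multiplication by $\eta$ is a derivation for the product $\star$, and $1\star1=\eta$. Hence \eqref{g} and \eqref{inner} give the Volterra equation
\begin{equation}\label{volterra}
\eta g=\mathsf P\star g,\qquad\text{where}\qquad\mathsf P_n=\frac{\chi(\eta)\,\eta}{\phi(\eta+n)}\,(ag)_n.
\end{equation}
Moreover, $|g-1|+|\mathsf P-1|\le C\eta^{3/4}$ on $(0,1]$.

Let $\nu:=\sum_n(g_n)^-$ be the sum of the negative parts. Since $a_n\ge0$, we have $\sum_n(\mathsf P_n)^-\le C\nu$. Near zero $\mathsf P_0>0$, and there this bound improves to $C\eta\nu$. So, for small $\eta$, \eqref{volterra} gives
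\[
\eta\,\nu(\eta)\le(1+C\eta^{3/4})\int_0^\eta\nu.
\]
The function $I:=\eta^{-1}\int_0^\eta\nu$ thus satisfies $I'\le C\eta^{-1/4}I$ and $I(0^+)=0$. Hence $\nu=0$ near zero. On all of $(0,1]$ we have $\eta\nu\le C\int_0^\eta\nu$, so $\nu\equiv0$ by Gronwall's lemma.

It follows that $\eta g_0\ge\mathsf P_0\star g_0$. The right-hand side would be positive at a first zero of the continuous function $g_0$. Therefore $g_0>0$ on $[0,1]$. In setting (L), $\Gamma=2g_0(1)$. In setting (C), $\Gamma\ge2a_{-1}g_0(1)=2a_1g_0(1)$.
\end{proof}

\section{Removing the frequency cutoff}\label{S6}

Fix a position $p\in\R$. For a function $f(y,\theta)$ we define its trace on $hX$ by
\[
f^\flat(x):=f(x-p,x/h).
\]
Then $\Lc_hf^\flat=(\Lambda f)^\flat$. The functions $e_l:=e^{il(\theta-(y+p)/h)}$, $l\in\Z$, have trace one. The folding operator
\[
\Pi f=\Pi_pf:=\sum_{l\in\Z}P(e_lf)
\]
moves each frequency into the band $|k|\le1/(2h)$. It preserves real functions, is $2\pi h$-periodic in $p$, and satisfies
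\begin{equation}\label{Pi}
(\Pi f)^\flat=f^\flat,\quad\Pi P=P,\quad\|\Pi f\|\le\|f\|,\quad\|(\Pi_p-\Pi_{p'})f\|\le2|p-p'|\,\|\partial_yf\|.
\end{equation}
The last bound holds because the $l$-th term involves only frequencies with $|l|/h\le2|k|$.

We now correct $U^\flat$ to an exact solution, treating the stress as an unknown. The extra parameter $c$ will play the role of a velocity in Section \ref{S8}.

\begin{proposition}\label{FAMILY}
Let $h$ be small, $p\in\R$ and $|c|\le he^{-1/(2h)}$. There are $\sigma(p,c)\in\R$ and a continuous function $u_{p,c}$ on $hX$ such that
\begin{equation}\label{upc}
\Lc_hu_{p,c}+w\,a(x/h)\sin u_{p,c}=w\big(\sigma(p,c)+c\,\psi^\flat\big).
\end{equation}
As $h\searrow0$, uniformly in $p$ and $c$, we have $\sup|u_{p,c}-Q(\cdot-p)|\to0$ and
\begin{equation}\label{sigma}
\sigma(p,c)=\rh\operatorname{Re}\big(i\Gamma e^{-ip/h}\big)-c+o(\rh+|c|).
\end{equation}
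The function $\sigma$ is $2\pi h$-periodic in $p$. Both $\sigma(p,c)$ and $u_{p,c}-U^\flat$, the latter in the supremum norm, are Lipschitz in $p$ with constant $o(1)$ and in $c$ with constant $C$.
\end{proposition}

\begin{proof}
\emph{Step 1: the stressed equilibrium.} For $\bar u\in\Ac$, the equation $\Lambda\bar u+wa\sin\bar u=w\sigma$ reads
\[
\av{a\sin\bar u}=\sigma,\qquad\bar u^\perp=-hw\,B(0)\sin\bar u.
\]
By the implicit function theorem, it has a small real solution $\bar u_\sigma$ that is analytic in $(\sigma,hw)$. This solution vanishes at $\sigma=0$, and its derivative in $\sigma$ there is $1+O(h)$ in $\Ac$. Define
\[
\Nc(v,\sigma):=a\big(\sin(\bar u_\sigma+U+v)-\sin\bar u_\sigma-\sin U\big),\qquad R:=w\,\Pi(1-P)(a\sin U).
\]
The map $\Nc$ is analytic from a neighborhood of zero in $\Wc\times\R$ to $\Wc$, with bounds uniform in $h$, and
\begin{equation}\label{Nexp}
\Nc(v,\sigma)=a\cos U\,v-\sigma\,a(1-\cos U)(1+O(h))+O(\|v\|^2+\sigma^2).
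\end{equation}
Suppose that a real $v=Pv$ and $\sigma$ solve
\begin{equation}\label{veq}
\Lambda v+w\Pi\Nc(v,\sigma)+R=wc\,\psi.
\end{equation}
Then $u_{p,c}:=(\bar u_\sigma+U+v)^\flat$ solves \eqref{upc}, by \eqref{BL} and \eqref{Pi}.

Let $G:=(\Lambda+1)^{-1}P$. We solve \eqref{veq}, together with an orthogonality condition, in the form
\begin{equation}\label{Feq}
v+G\big(w\Pi\Nc(Pv,\sigma)-Pv\big)=G(wc\,\psi-R),\qquad(v,Q')=0.
\end{equation}
Any solution of \eqref{Feq} has $v=Pv$.

\emph{Step 2: the linearized problem.} Let $G_0$ be the multiplier $(1+|k|)^{-1}$. We have $\phi(\eta)\ge|\eta|/C$ for $|\eta|\le1/2$, and $\phi(\eta)/|\eta|\to1$ as $\eta\to0$. In setting (C), also $|hk+n|\ge1/2$ in the band when $n\ne0$. Hence $G\to G_0\av{\cdot}$ in operator norm, and
\begin{equation}\label{edge}
\|G\Pi f\|\le Ch\|f\|\qquad\text{if $\hat f$ is supported in }\Big\{\frac1{2h}\le|k|\le\frac3{4h}\Big\},
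\end{equation}
because $\Pi$ sends these frequencies to $|k|\ge1/(4h)$.

Let $f\in\Ac\oplus\Wc$ be fixed. The part of $f\,Pv$ with $|k|>3/(4h)$ has norm $o(1)\|v\|$. So \eqref{edge} gives $\|G(\Pi-P)(f\,Pv)\|=o(1)\|v\|$. Likewise $\|G_0\av{f\,(1-P)v}\|=o(1)\|v\|$. By \eqref{close} and \eqref{Nexp}, the derivative at zero of the left-hand sides of \eqref{Feq} therefore converges in operator norm, uniformly in $p$, to
\[
(v,\sigma)\longmapsto\Big(v+G_0\av{(a\cos Q-1)v}-\sigma G_0Q',\ (v,Q')\Big).
\]

We claim that this operator is invertible. It is triangular, and its diagonal block on $v^\perp$ is the identity. Its diagonal block on $(v_0,\sigma)$ is the identity plus a compact operator, because $\hat v_0\mapsto(1+|k|)^{-1}\,e^{-|\cdot|}*\hat v_0$ is compact on $L^1(\R)$. An element of the kernel of this block satisfies
\[
(1+|k|)\hat v_0=Y+\sigma e^{-|k|},\qquad\text{where }Y:=e^{-|\cdot|}*\hat v_0.
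\]
Multiply by $e^{-|k|}$ and integrate. Since $e^{-|\cdot|}*e^{-|\cdot|}=(1+|k|)e^{-|k|}$, we get $\sigma=0$. Then $Y-Y''=2\hat v_0=2Y/(1+|k|)$. The bounded solutions of this ordinary differential equation are the multiples of $(1+|k|)e^{-|k|}$. So $v_0$ is a multiple of $Q'$, and $(v,Q')=0$ forces $v_0=0$. The claim follows.

\emph{Step 3: the nonlinear problem.} By \eqref{decay} and \eqref{edge},
\[
\|GR\|\le Che^{-1/(2h)}+Ce^{-3/(4h)}\le Che^{-1/(2h)}.
\]
The inverse function theorem, with constants uniform in $h$ and $p$, gives a unique small solution of \eqref{Feq}. It is real, periodic in $p$, Lipschitz in $c$ with constant $C$, and satisfies
\begin{equation}\label{vsmall}
\|v\|+|\sigma|\le Che^{-1/(2h)}.
\end{equation}
Since $v=Pv$, we have $\|\partial_yv\|\le Ce^{-1/(2h)}$, and then $\|\partial_y\Nc(v,\sigma)\|\le Ce^{-1/(2h)}$. Also, $\|\partial_y(1-P)(a\sin U)\|\le Ch^{-1}e^{-1/(2h)}$ by \eqref{decay}. By the last bound in \eqref{Pi}, the solution is Lipschitz in $p$ with constant $Ch^{-1}e^{-1/(2h)}$. Together with \eqref{close}, this proves all the assertions except \eqref{sigma}.

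\emph{Step 4: the value of the stress.} We pair \eqref{veq} with $\psi$ and use \eqref{Nexp}. Differentiating \eqref{BL} gives $\Lambda\psi+wP(a\cos U\,\psi)=0$. Both $v$ and $\psi$ are band-limited, so
\[
\big(\Pi(a\cos U\,v),\psi\big)=\sum_l(e_l\,a\cos U\,v,\psi)=\big(v,\Pi(a\cos U\,\psi)\big).
\]
Therefore
\[
\big(\Lambda v+w\Pi(a\cos U\,v),\psi\big)=w\big(v,\Pi(1-P)\partial_y(a\sin U)\big).
\]
By \eqref{decay}, the Fourier transform of $\Pi(1-P)\partial_y(a\sin U)$ is bounded by $Ch^{-1}e^{-1/(2h)}$. By \eqref{vsmall}, this pairing is $O(e^{-1/h})=o(\rh)$. The quadratic remainder in \eqref{Nexp} contributes $O(h^2e^{-1/h})$. By \eqref{close}, both $(\Pi(a(1-\cos U)),\psi)$ and $(\psi,\psi)$ tend to $(Q',Q')=1$. We conclude that
\begin{equation}\label{balance}
\sigma(1+o(1))=(R,\psi)-c(1+o(1))+o(\rh).
\end{equation}

It remains to compute $(R,\psi)$. We have $R=w\sum_{l\ne0}P(e_l\,a\sin U)$ and $\psi\sin U=\partial_y(1-\cos U)$. The Fourier transform of $\psi\sin U$ is continuous, being a convolution of two $L^2$ functions. So $T$ has a continuous representative on $k>0$, and \eqref{ST} gives
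\[
(R,\psi)=w\sum_{l\ne0}(e_l\,a\sin U,\psi)=\frac{2w}h\sum_{l\ge1}l\,e^{-l/h}\operatorname{Re}\Big(ie^{-ilp/h}\av{e^{il\theta}a\,T(l/h)}\Big).
\]
By \eqref{decay}, the terms with $l\ge2$ add up to $O(h^{-1}e^{-2/h})$. For $0<k\le2/h$ we have $T(k)=1+\int_0^kE+O(h^{3/4})$, and so $T(1/h)\to g(1)$ by Proposition \ref{LIMIT}. Thus $(R,\psi)=\rh\big(\operatorname{Re}(i\Gamma e^{-ip/h})+o(1)\big)$, and \eqref{balance} gives \eqref{sigma}.
\end{proof}

\section{A sliding argument and proof of Theorem \ref{MAIN}}\label{S7}

We work with \eqref{EQh}. Let $u_p:=u_{p,0}$ and
\[
\sigma_+:=\max_p\sigma(p,0),\qquad\sigma_-:=\min_p\sigma(p,0).
\]
We fix $R_0$ such that, for small $h$ and all $p$ and $c$,
\begin{equation}\label{R0}
|u_{p,c}|\le\tfrac1{10}\ \text{ for }x\le p-R_0,\qquad|u_{p,c}-2\pi|\le\tfrac1{10}\ \text{ for }x\ge p+R_0,
\end{equation}
and $-\frac1{10}\le u_{p,c}\le2\pi+\frac1{10}$ everywhere.

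Each $u_p$ is a dislocation under the stress $\sigma(p,0)$. By continuity, a dislocation exists under every $\sigma\in[\sigma_-,\sigma_+]$. By \eqref{sigma}, \eqref{scales} and \eqref{Theta},
\[
\sigma_\pm=\pm(|\Gamma|+o(1))\,\rh=\pm(\Theta+o(1))\,\se.
\]

We now show that no other stress is possible. Suppose that $u$ is a dislocation under a stress $\sigma>\sigma_+$. Let $M:=w\max a$ and $\delta:=w(\sigma-\sigma_+)/M>0$. Set $d:=u_p-u$ and $\bar d(p):=\sup d$, which is a continuous function of $p$. Then
\begin{equation}\label{slide}
(\Lc_h+M)d\le Md-wa\,(\sin u_p-\sin u)-M\delta.
\end{equation}
The operator $-\Lc_h$ generates a Markov semigroup. Hence, on bounded functions, $(\Lc_h+M)^{-1}$ is the convolution with a nonnegative kernel of mass $1/M$.

The right-hand side of \eqref{slide} is at most $2Md^+-M\delta$. So $\bar d\le2\bar d^+-\delta$, and in particular $\bar d$ never vanishes.

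Now take $p$ so large that $u>2\pi-1$ for $x\ge p-R_0$. By \eqref{R0}, at any point where $d>0$ the values of $u$ and $u_p$ both lie in $[-1,1]$ or both lie in $[2\pi-1,2\pi+1]$. There $\sin u_p\ge\sin u$. The right-hand side of \eqref{slide} is then at most $Md^+-M\delta$ everywhere. This gives $\bar d\le\bar d^+-\delta$, so $\bar d(p)<0$ for this $p$.

By continuity, $u>u_p$ for all $p\in\R$. Sending $p\to-\infty$ gives $u\ge2\pi-\frac1{10}$ everywhere, contrary to Definition \ref{DEF}. The case $\sigma<\sigma_-$ is symmetric: one reverses the inequalities and starts from $p$ very negative. This proves the first part of Theorem \ref{MAIN}, and shows that $\Theta$ does not depend on $N$.

Statements (i) and (ii) are Lemma \ref{POS}. The analyticity of $\Theta^2$ follows from Proposition \ref{LIMIT} and \eqref{Theta}. The admissible modulations form a convex open subset of an affine Banach space, and $\Theta\not\equiv0$ by (ii). So the zero set of $\Theta$ is closed and has empty interior. The expansion in (iii) is computed in Appendix \ref{APP}. \qed

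\section{Depinning and proof of Theorem \ref{MOTION}}\label{S8}

After the dilation of Section \ref{S2}, which changes velocities by the factor $w=1+o(1)$, equation \eqref{PAR} becomes
\[
\mathcal P(u):=\partial_tu+w^{-1}\Lc_hu+a(x/h)\sin u-\lambda'\rh=0,\qquad\text{where }\lambda':=\lambda\se/\rh.
\]
This equation obeys the comparison principle for bounded functions, again by the Markov property.

Fix $\delta'>0$ and set
\[
c(p):=\rh\big(\operatorname{Re}(i\Gamma e^{-ip/h})-\lambda'+\delta'\big).
\]
For small $h$ this value is admissible in Proposition \ref{FAMILY}. Moreover $c'(p)=o(1)$ and, by \eqref{sigma},
\[
\sigma(p,c(p))=(\lambda'-\delta'+o(1))\,\rh.
\]
Let $\nu:=\frac18\min a$ and $d(t):=\frac65e^{-\nu t}$, and choose $M$ with $MQ'(R_0)\ge\max a+2\nu$. Let $p(t)$ solve $\dot p=c(p)+Md$, and define
\[
v:=u_{p(t),c(p(t))}\qquad\text{and}\qquad\underline u:=v-d.
\]
By Proposition \ref{FAMILY}, $\partial_tv=-\dot p\,(\psi^\flat+o(1))$ for almost every $t$, uniformly in $x$. Using \eqref{upc} and \eqref{close}, we find
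\[
\mathcal P(\underline u)=-(\delta'+o(1))\,\rh-Md\,\big(Q'(x-p)+o(1)\big)+\nu d+a\big(\sin(v-d)-\sin v\big).
\]
Where $|x-p|\ge R_0$, the last term is at most $-2\nu d$, by \eqref{R0} and because $\cos\frac{13}{10}>\frac14$. Where $|x-p|\le R_0$, it is at most $d\max a$. In both cases $\mathcal P(\underline u)\le0$ for small $h$, independently of $p(0)$.

The initial datum is a transition. So, by \eqref{R0}, it lies above $\underline u(0,\cdot)$ if $p(0)$ is large. Hence $u\ge\underline u$ for all times, and $x(t)\le p(t)+R_0+1$ for large $t$.

Define $V(s):=-\operatorname{sign}(s)\sqrt{(s^2-|\Gamma|^2)_+}$. Separation of variables shows that the solutions of $\dot p=c(p)$ have mean velocity $\rh V(\lambda'-\delta')$. Since $V$ is continuous and $d(t)\to0$, comparison for ordinary differential equations shows that $p(t)$ has the same mean velocity. Therefore
\[
\limsup_{t\to+\infty}\frac{x(t)}t\le\rh\,V(\lambda'-\delta').
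\]
Changing the signs of $\delta'$ and $d$, and taking $p(0)$ very negative, gives a supersolution. It yields the lower bound $\rh V(\lambda'+\delta')$ for the lower limit of $x(t)/t$. By \eqref{scales} and \eqref{Theta},
\[
\rh V(\lambda')=-\big(\operatorname{sign}(\lambda)\sqrt{(\lambda^2-\Theta^2)_+}+o(1)\big)\,\se.
\]
Choosing $\delta'$ small in terms of $\delta$ completes the proof. \qed

\appendix
\section{The constant $\Theta$ for weak modulations}\label{APP}

We work in setting (C). When $a\equiv1$ we have $\kappa=0$ and $b=0$, and the iterates of \eqref{T0} vanish on $(0,1/2]$. By \eqref{inner}, $q=-1/\eta$ for $\eta>1/2$. So the corresponding function $g^0$ equals $1$ on $[0,1/2]$ and $1-\log(2\eta)$ on $[1/2,1]$.

For general $a$ we have $\kappa=O(|a-1|^2)$. We linearize \eqref{g} and \eqref{inner} at $a\equiv1$. The Fourier modes decouple, and the mode $n=-1$ satisfies, to first order,
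\[
g_{-1}=g^0\star q_{-1},\qquad q_{-1}=\frac{\chi(\eta)}{1-\eta}\,\big(a_{-1}g^0+g_{-1}\big).
\]
The solution is $q_{-1}=a_{-1}\chi(\eta)(1-\eta)^{-2}$. Hence
\[
g_{-1}(1)=a_{-1}\int_{1/2}^1\frac{1-\log2x}{x^2}\,dx=a_{-1}\log2,
\]
and
\[
\frac\Gamma2=a_{-1}(1-\log2)+a_{-1}\log2+O(|a-1|^2)=a_{-1}+O(|a-1|^2).
\]
Thus $\Theta=2|a_1|+O(|a-1|^2)$. The terms $\log2$ come from the frequency cutoff and cancel. What remains is the value predicted by the frozen profile, as it must be at first order in $a-1$.

\end{document}
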